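\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\Cl}{\mathscr C_\infty}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\sC}{\mathsf C}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}

\begin{document}
\title{Unique continuation and arithmetic rigidity on the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study harmonic functions of unrestricted growth on the supercritical percolation cluster. In dimensions $d\ge3$, the gradient of a nonconstant harmonic function is nonzero on a positive proportion of the edges, a property which fails on the full lattice. In dimensions $d\ge2$, every integer-valued harmonic function is constant, as conjectured by Bou-Rabee, Cooperman and Dario. We also give a negative answer to their question of whether a harmonic function bounded on a set of positive density must be constant.
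\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Harmonic functions of polynomial growth on the percolation cluster resemble harmonic polynomials \cite{Ba,BDKY,AD}. Bou-Rabee, Cooperman and Dario \cite{BCD} discovered that at small scales they are more rigid than their lattice counterparts. For example, an integer-valued harmonic function of linear growth is constant. They asked for such statements without any growth assumption, and for a unique continuation principle that holds because of the disorder.

Homogenization alone cannot answer these questions, since a general harmonic function may change by a large factor across every edge. In this article we answer them with a different tool. The harmonic functions in a box form a space whose dimension has the order of the surface area, while the disorder provides independent tests of these functions in proportion to the volume.

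\subsection{Main results}
Consider Bernoulli bond percolation on $\Z^d$ with parameter $\mathfrak p\in(\mathfrak p_c(d),1)$, and let $\Cl$ be its infinite cluster. A function on $\Cl$ is \emph{harmonic} if its value at each vertex is the average of its values at the neighbors in $\Cl$.

On $\Z^2$, a harmonic function which vanishes, or is merely bounded, on most sites is constant. This theorem of Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS} was extended to periodic planar graphs in \cite{BCG}, and its method underlies the localization results of \cite{DS,LZ}. It fails for $d\ge3$: as noted in \cite{BLMS}, the harmonic function $(3+2\sqrt2)^{x_3}(-1)^{x_1}\mathbf 1_{\{x_1=x_2\}}$ lives on a hyperplane. Such functions also lead to counterexamples for stationary uniformly elliptic conductances \cite{Bo}. Our first theorem says that percolation, with any parameter, restores unique continuation.

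\begin{theorem}\label{t.uc}
Let $d\ge3$. There is $\varepsilon(d,\mathfrak p)>0$ such that, almost surely, every nonconstant harmonic function $u:\Cl\to\R$ satisfies
\[
\liminf_{R\to\infty}R^{-d}\,\bigl|\{\text{edges $xy$ of $\Cl$ in }B_R:\ u(x)\ne u(y)\}\bigr|\ge\varepsilon .
\]
\end{theorem}

Our second theorem solves \cite[Problem 1.4]{BCD}.

\begin{theorem}\label{t.int}
Let $d\ge2$. Almost surely, every harmonic function $u:\Cl\to\Z$ is constant. More precisely, if $u:\Cl\to\mathbb Q$ is harmonic and nonconstant, then the primes which divide the denominator of no value of $u$ have density zero among the primes.
\end{theorem}

Nonconstant rational-valued harmonic functions exist, since a real one may be composed with any $\mathbb Q$-linear map $\R\to\mathbb Q$. For the Abelian sandpile on $\Cl$, the theorem says that total mass is, up to a multiple, the only additive integer quantity conserved by toppling.

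Problem 1.7 of \cite{BCD} asks one to show that a harmonic function which is bounded on a set of positive lower density is constant. This is false.

\begin{theorem}\label{t.ex}
Let $d\ge2$ and $\gamma>0$, and let $X\subset\R^d\setminus\{0\}$ be compact with connected complement. For every sufficiently large $\Lambda$, almost surely, there is a nonconstant harmonic function on $\Cl$ which is $O(\exp(|x|^\gamma))$ and is bounded on $\Cl\cap\bigcup_{k\ge0}\Lambda^kX$.
\end{theorem}

When $X$ is a closed ball, this set has positive lower density by the ergodic theorem.

\subsection{Open questions}
Theorem \ref{t.uc} concerns exact zeros. We do not prove its analogue for bounded sets, which in view of Theorem \ref{t.ex} should take the following form.

\begin{problem}
For $d\ge3$, show that a harmonic function on $\Cl$ which is bounded outside a set of sufficiently small upper density is constant.
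\end{problem}

\subsection{Method and paper outline}
Our basic object is a \emph{socket}: a cavity in the cluster, crossed by a network whose conductance takes one of many values. Section \ref{s.pre} recalls the results we use. In Section \ref{s.sock} we show that a space of harmonic functions which sends no current through most sockets sends no current through most edges. The other input to Theorems \ref{t.uc} and \ref{t.int} is that a constrained function can use a socket only when its conductance has an exceptional value. In Section \ref{s.int} the constraint is integrality, and in Section \ref{s.uc} it is the presence of a nearby zero. Section \ref{s.ex} proves Theorem \ref{t.ex} and depends only on Section \ref{s.pre}.

Several ingredients have precedents. Ladder gadgets and resampling were used in \cite{BCD}, and random linear constraints in \cite{DS}. Lemma \ref{l.sample} is a sample compression bound \cite{LW}, related to the pinning of random matrices \cite{CO}. Lemma \ref{l.one} is modeled on rank-one perturbation theory \cite{SW}. Section \ref{s.uc} combines a Peierls bound with a density iteration in the style of De Giorgi. Section \ref{s.ex} uses the classical duality between Runge approximation and unique continuation, together with an approximate three-spheres inequality; for periodic media, see \cite{KZ,AKS}.

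\section{Preliminaries}\label{s.pre}
\subsection{Notation}
The configuration is $\ba\in\{0,1\}^{E(\Z^d)}$, and $\Delta_\ba u(x)=\sum_y\ba(xy)(u(y)-u(x))$. Functions on $\Cl$ are extended by zero, and may take values in any commutative ring. A \emph{dipole} is a pair of vertices $e=(s,t)$, and $\nabla u(e)=u(s)-u(t)$. The \emph{current} of $u$ is the restriction of $\nabla u$ to the open edges, and $S(u)$ is its support.

For $Q\subset\Z^d$, let $\partial Q$ be the set of vertices of $Q$ with a lattice neighbor outside $Q$. Let $\cE_Q(u)$ be the sum of $|\nabla u|^2$ over the open edges in $Q$. We write $B_r(x)$ for Euclidean balls and $\|u\|_B$ for the root mean square of $u$ over $\Cl\cap B$. Constants $c,C$ depend on $d$ and $\mathfrak p$ unless stated otherwise. Events which quantify over harmonic functions are analytic sets, hence measurable.

\subsection{Percolation and homogenization}
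For large $R$, each of the following has probability at least $1-\exp(-R^c)$; see \cite{PP,Ba} and \cite[Proposition 2.3]{BCD}.
\begin{itemize}
\item[(P1)] $|\Cl\cap B_R|\ge cR^d$.
\item[(P2)] In the region between concentric cubes of sides $R$ and $R'\in[2R,3R]$, all open paths of diameter at least $R/10$ are connected to each other.
\item[(P3)] The set $\Cl\cap B_{cR}$ is connected within $Q=[-R,R]^d$, and every $u$ satisfies $\inf_{a\in\R}\|u-a\|_{B_{cR}}\le CR^{1-d/2}\cE_Q(u)^{1/2}$.
\end{itemize}
Under (P1), the norms $\|P\|_{B_R}$ and $\sup_{B_R}|P|$ are comparable for polynomials of bounded degree.

Let $\mathcal A_k$ be the space of harmonic functions on $\Cl$ with $\|u\|_{B_R}=o(R^{k+1})$.

\begin{theorem}[{\cite[Theorem 2]{AD}}]\label{t.AD}
There are $\delta_0>0$ and a random scale $\mathcal X$ with a stretched exponential tail such that the following hold for each $k$, with $C$ depending on $k$.
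\begin{itemize}
\item[(i)] Each $\phi\in\mathcal A_k$ has a harmonic polynomial $P$ of degree at most $k$ such that $\|\phi-P\|_{B_r}\le Cr^{-\delta_0}\sup_{B_r}|P|$ for all $r\ge\mathcal X$. Every such $P$ arises in this way.
\item[(ii)] If $u$ is harmonic on $\Cl\cap B_R$, there is $\phi\in\mathcal A_k$ with $\|u-\phi\|_{B_r}\le C(r/R)^{k+1}\|u\|_{B_R}$ for all $r\in[\mathcal X,R/2]$.
\end{itemize}
\end{theorem}

In particular, there is a harmonic map $\ell:\Cl\to\R^d$ with $\|\ell-x\|_{B_R}=o(R)$, unique up to a constant. The \emph{polarization} of a dipole $e$ is $v(e)=\nabla\ell(e)\in\R^d$ if both its points lie in $\Cl$, and $v(e)=0$ otherwise. This field is stationary, and it is nonzero on a positive density of open edges.

For $d\ge3$, let $G$ be the Green's function of $\Cl$ and put $g_e=G(\cdot,s)-G(\cdot,t)$. Summing the expansion of $\nabla G$ in \cite[Proposition 2.6]{BCD} along a path from $s$ to $t$ gives a constant $\bar c>0$ such that, almost surely, for every dipole $e$ in $\Cl$,
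\begin{equation}\label{e.dipole}
g_e(x)=\bar c\,|x|^{-d}\,v(e)\cdot x+o(|x|^{1-d})\qquad\text{as }x\to\infty\text{ in }\Cl .
\end{equation}

\subsection{Expansion}
\begin{theorem}[{\cite[Theorem 1]{BV}}]\label{t.BV}
If a finite symmetric subset of $SL_2(\Z)$ generates a Zariski dense subgroup, then the Cayley graphs of the reductions of this subgroup modulo $m$, for $m\ge2$, are expanders. The reduction is all of $SL_2(\Z/m\Z)$ whenever $m$ is coprime to a certain fixed integer.
\end{theorem}

\section{Sockets}\label{s.sock}
We first construct sockets, then prove an abstract sampling lemma. Two applications of the lemma give Proposition \ref{p.comp}, which compares sockets with typical edges.

\subsection{Gadgets}\label{ss.gad}
Fix large integers $L$ and $W\ge3L$. The \emph{core} $\sC$ is the set of vertices of $[1,L]^d$ with at most one coordinate in $\{1,L\}$. Let $E(\sC)$ be the set of edges meeting $\sC$. The \emph{terminals} are the vertices outside $\sC$ adjacent to $\sC$. We tile $\Z^d$ by \emph{cells}, translates of a cube of side $W$ with the core at its center, and use the same notation in each cell.

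A core is \emph{sealed} if all edges joining it to terminals are closed. A \emph{gadget} for the terminals $s\ne t$ is a connected graph $\Gamma$ with edges in $E(\sC)$ whose only terminals are $s$ and $t$. A core \emph{carries} $\Gamma$ if the edges of $\Gamma$ are open and all other edges of $E(\sC)$ touching $\Gamma$ or a terminal are closed. Seen from outside, it then acts as one edge $st$, whose conductance is the effective conductance of $\Gamma$.

Put $H=L-4$. A Hamiltonian path in the first $d-1$ coordinates embeds the planar grid $[1,H^{d-1}]\times[1,H]$ in $[3,L-2]^d$, with its bottom row on the bottom face. The shell $\sC\setminus[3,L-2]^d$ is $2$-connected. Any two terminals can be assigned distinct neighbors in it, which is why we removed the ridges of the cube. By Menger's theorem, any two terminals can therefore be joined to any two vertices of the bottom row by disjoint wires in the shell. Thus every connected subgraph of the grid with two marked vertices in the bottom row yields a gadget.

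Apply this to the ladder on the first two columns, marked in row $1$, with a rung in row $H$ and an arbitrary set of rungs in rows $2,\dots,H-1$. Going down one row changes the resistance by $r\mapsto r+2$ if there is no rung, and by $r\mapsto(r+2)/(r+3)$ if there is one. These maps are injective and have disjoint ranges. For each pair $(s,t)$ we obtain $K=2^{H-2}$ gadgets $\Gamma_1,\dots,\Gamma_K$, each with at most $CL^{d-1}$ edges. Their conductances $\xi_1,\dots,\xi_K$ are distinct fractions, with numerator and denominator at most $e^{CL}$.

Being sealed and carrying $\Gamma_k$ are disjoint events, each of probability at least $\rho=\exp(-CL^{d-1})$. Fix $(s,t)$. By independent thinning we give each cell the label $0$ with probability $\rho$, only when its core is sealed, and the label $k\in\{1,\dots,K\}$ with probability $\rho/K$, only when its core carries $\Gamma_k$. A cell with a positive label is a \emph{socket}, and we identify it with its dipole $(s,t)$. Labels are independent of each other and of the edges outside the sets $E(\sC)$.

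\subsection{A sampling lemma}
\begin{lemma}\label{l.sample}
Let $\psi_1,\dots,\psi_N$ be linear maps on a finite-dimensional vector space, and for each $J\subset\{1,\dots,N\}$ let $V_J$ be a subspace. Mark each index independently with probability $\pi$. Let $J$ be any random set of marked indices, and let $Z$ be the number of $i$ for which $\psi_i$ is not identically zero on
\[
V'=\{w\in V_J:\ \psi_jw=0\text{ for all marked }j\notin J\}.
\]
Then $\E Z\le C(N/\pi)^{1/2}\bigl(\log 2N+\E|J|+\E\dim V_J\bigr)^{1/2}$, with $C$ universal.
\end{lemma}

\begin{proof}
The space $V'$ is cut out of $V_J$ by a set $J'$ of at most $\dim V_J$ marked indices outside $J$. The pair $(J,J')$ determines the set $Y$ of indices outside $J\cup J'$ whose map is nonzero on $V'$. No element of $Y$ is marked, and $Z\le|J|+|Y|$.

Fix an integer $1\le k\le\pi N$. The probability that some disjoint marked $J,J'$ with $|J|+|J'|\le k$ determine an unmarked set $Y$ of size at least $y$ is at most
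\[
\sum_{j\le k}\frac{(2\pi N)^j}{j!}\,e^{-\pi y}\le(2e\pi N/k)^ke^{-\pi y}.
\]
This is at most $e^{-k}$ for $y=C(kN/\pi)^{1/2}$. Sum over $k\ge\log2N$. Outside an event of probability $1/N$, we get $Z\le C(kN/\pi)^{1/2}$ with $k=\lceil\log2N\rceil+|J|+\dim V_J$; this bound is trivial when $k>\pi N$. Jensen's inequality concludes.
\end{proof}

\subsection{From sockets to all edges}
We work over a field $\F$ in one of two settings:
\begin{itemize}
\item $\F=\R$, and we put $\tau=0$;
\item $\F=\F_q$, where $q$ is uniform in a finite set $\mathcal P$ of primes and independent of the configuration and labels, and we put $\tau=W^d/|\mathcal P|$.
\end{itemize}
For each pair of terminals, fix an event $\cL_{s,t}$ which depends on the edges of the cell outside $E(\sC)$ and implies that these edges connect $s$ to $t$. When it occurs, the pair is \emph{tested}. A cell is \emph{regular} if two conditions hold. First, at most one component of its open edges outside $E(\sC)$ contains both a terminal and a boundary vertex of the cell. Second, the terminals of that component, the \emph{main terminals}, form a connected graph when tested pairs are joined.

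A gadget is \emph{active} for a space $\cH$ of functions if some $h\in\cH$ has $h(s)\ne h(t)$ or has nonzero current entering the gadget.

\begin{prop}\label{p.comp}
Suppose that for arbitrarily large cubes $Q$ made of cells there is a random vector space $\cH$ of $\F$-valued functions, harmonic on $Q$, such that in each cell of $Q$ and for each pair $(s,t)$,
\begin{gather*}
\frac1K\sum_{k=1}^K\P[\cL_{s,t}\text{ holds and the gadget is active}\mid\text{the core carries }\Gamma_k]\le\alpha,\\
\P[\text{some $h\in\cH$ has nonzero current on }E(\sC)]\ge\theta .
\end{gather*}
Then $\theta\le\P[\text{the cell is not regular}]+e^{-cL}+CL^{2d}(\alpha+\tau/\rho)^{1/4}$.
\end{prop}

\begin{proof}
Let $Q$ have $n$ cells. Below, $o(\cdot)$ refers to $n\to\infty$.

\step{Step 1: A dimension bound.}
Let $\bb$ be a configuration and $F\subset Q$. Delete one vertex from each component of the graph induced by $\bb$ on $Q$, and let $\nu$ be the nullity over $\F$ of the resulting reduced Laplacian. The currents in $Q$ of the functions which are $\bb$-harmonic on $Q\setminus F$ form a space $V(F)$ with
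\[
\dim V(F)\le\nu+|\partial Q|+|F|.
\]
Indeed, subtract constants so that the function vanishes at the deleted vertices. It is then determined, up to the kernel, by its induced Laplacian, which is supported on $\partial Q\cup F$.

The determinant of the reduced Laplacian has absolute value in $[1,(2d)^{|Q|}]$. Hence $\nu=0$ over $\R$, and over $\F_q$ the determinant is divisible by $q^\nu$. So the sum of $\nu$ over all primes is at most $C|Q|$. In both settings $\E\nu\le C\tau n$, provided $\bb$ is independent of $q$.

\step{Step 2: From sockets to sealed cores.}
Fix $(s,t)$ and erase the labels of cells in which $\cL_{s,t}$ fails. Let $\bb$ be obtained by closing $E(\sC)$ in each labeled cell of $Q$. Given $\bb$, $\F$ and the set of labeled cells, each of them is a socket independently with probability $1/2$.

Apply Lemma \ref{l.sample} conditionally, with the sockets marked and $\psi_z=h(s_z)-h(t_z)$. This is a function of the $\bb$-current because the pair is tested. Let $J$ be the set of active sockets, and let $V_J=V(F)$ with $F$ the set of their terminals $s_z,t_z$. The $\bb$-currents of $\cH$ lie in $V'$. Also $\E|J|\le\alpha\rho n$, and the expected number of labeled cells is at most $2\rho n$.

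Let $\beta_{s,t}$ be the average over cells of the conditional probability, given that the core is sealed, that $\cL_{s,t}$ holds and some $h\in\cH$ has $h(s)\ne h(t)$. Counting cells with label $0$, and using the Cauchy--Schwarz inequality,
\[
\rho n\beta_{s,t}\le\E Z\le C(\rho n)^{1/2}\bigl(\alpha\rho n+\tau n+o(n)\bigr)^{1/2}.
\]
Thus $\beta_{s,t}\le C(\alpha+\tau/\rho)^{1/2}+o(1)$.

\step{Step 3: From sealed cores to typical cores.}
Now mark a regular cell if its core is sealed. This has probability $\sigma\in[\rho,e^{-cL}]$. Obtain $\bb$ by resampling $E(\sC)$ in each marked cell of $Q$, conditionally on not being sealed. Given $\bb$, the regular cells are marked independently with probability $\sigma$.

Let $J$ be the set of marked cells in which some $h\in\cH$ is nonconstant on the main terminals. By regularity, $\E|J|\le\sigma n\sum_{s,t}\beta_{s,t}$. Let $V_J=V(F)$, where $F$ consists of the cores and terminals of the cells in $J$. Let $\psi_z$ restrict a current to $E(\sC)$ in the cell $z$.

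Take $h\in\cH$. In a marked cell outside $J$, the core and the components of the other terminals are unions of finite clusters of $\ba$ contained in the cell. Redefine $h$ on them to be its common value on the main terminals, or $0$ if there are none. The new function is $\ba$-harmonic on $Q$ and is constant on the core and terminals of each such cell. Its $\bb$-current therefore lies in $V'$, and it agrees with the current of $h$ in every unmarked cell. Lemma \ref{l.sample} gives
\[
n\bigl(\theta-\P[\text{not regular}]-\sigma\bigr)\le C(n/\sigma)^{1/2}\Bigl(L^d\sigma n\sum_{s,t}\beta_{s,t}+\tau n+o(n)\Bigr)^{1/2}.
\]
There are at most $CL^{2d}$ pairs. Insert Step 2 and let $n\to\infty$.
\end{proof}

\section{Integer-valued harmonic functions}\label{s.int}
We reduce modulo a prime $q$. Certain very rare gadgets force both their voltage and their current to vanish modulo $q$. They imply that only one conductance can make a socket active, and Proposition \ref{p.comp} then applies.

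Let $\Z_q$ denote the $q$-adic integers. Let $\cH_q$ be the space of reductions modulo $q$ of the functions $u:\Z^d\to\Z_q$ with $\Delta_\ba u=0$. Let $\theta_q$ be the probability that some element of $\cH_q$ has nonzero current on a given edge.

\begin{prop}\label{p.primes}
For large $M$, the average of $\theta_q$ over the primes $q\in(M,2M]$ is at most $\exp(-(\log M)^c)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.int} assuming Proposition \ref{p.primes}]
The bound is summable along $M=2^j$. So almost surely, for every edge $e$, the proportion of primes in $(2^j,2^{j+1}]$ for which $\cH_q$ has nonzero current on $e$ tends to zero. Let $u$ be rational-valued and harmonic, with $\nabla u(e)\ne0$ on an open edge $e$. If $q$ is large and divides no denominator of $u$, then $u$ takes values in $\Z_q$ and $\nabla u(e)$ is a unit. Such primes therefore have density zero.
\end{proof}

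\subsection{Pins}
A gadget is a \emph{$q$-pin} if, for every $\Z_q$-valued function which is harmonic at its non-terminal vertices, both $u(s)-u(t)$ and the current entering it lie in $q\Z_q$.

\begin{lemma}\label{l.pin}
There are $c,q_0>0$ such that, for large $L$, every pair of terminals has a $q$-pin for every prime $q\in[q_0,\exp(cL^d)]$.
\end{lemma}

\begin{proof}
\step{Step 1: A long ladder.}
In the right half of the planar grid of Section \ref{ss.gad}, start two rails at adjacent vertices of the bottom row and run them up adjacent columns. Using the top two rows, make a U-turn into the next two columns. Run down, turn again using the bottom two rows, and so on. Rungs may be placed in rows $3,\dots,H-2$. This gives at least $cL^d$ disjoint pairs of consecutive rung positions.

Record the voltage between the rails and the current along them as a column vector. At the far end it is $(w,0)^T$, with $w\in\Z_q$. Moving towards the entrance, a rail edge multiplies it by $\mathsf S=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and a rung multiplies it by $\mathsf U=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. At the entrance it equals $w(a,b)^T$, where $(a,b)^T$ is the first column of the product.

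Let $X\subset\mathsf G=SL_2(\Z/q^2\Z)$ be the set of partial products obtainable at some stage. The next pair of rung positions offers the factors $\mathsf S^2$, $\mathsf S^2\mathsf U$ and $\mathsf U\mathsf S^2$. So the next set contains a translate of $X\cup\mathsf UX\cup\mathsf U'X$, where $\mathsf U'=\mathsf S^{-2}\mathsf U\mathsf S^2$. The noncommuting unipotents $\mathsf U,\mathsf U'$ generate a Zariski dense subgroup, and $|gX\setminus X|=|g^{-1}X\setminus X|$ for every $g$. By Theorem \ref{t.BV}, for $q\ge q_0$ the set grows by at least $c\min(|X|,|\mathsf G\setminus X|)$. After $C\log q$ pairs it is all of $\mathsf G$.

\step{Step 2: Two ladders in series.}
Choose the rungs so that $(a_1,b_1)\equiv(1,q)$ modulo $q^2$. Build a mirror-image ladder in the left half of the grid, with $(a_2,b_2)\equiv(1,-q)$. Join the two in series along the bottom row and wire them to $s$ and $t$.

The current $j$ through the gadget is a $\Z_q$-multiple of $b_1$, so $j\in q\Z_q$. The voltage is $j\,(a_1/b_1+a_2/b_2+m)$, where $m\in\Z$ is the length of the wires. Now $q^2$ divides $a_1b_2+a_2b_1$, while $b_1b_2$ is $q^2$ times a unit. So the voltage also lies in $q\Z_q$.
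\end{proof}

\subsection{Only one conductance can be active}
\begin{lemma}\label{l.one}
Suppose that $(s,t)$ has a $q$-pin and that $\xi_1,\dots,\xi_K$ are distinct units modulo $q$. For almost every configuration outside $E(\sC)$, there is at most one $k$ such that $\Gamma_k$, when carried by the core, is active for $\cH_q$.
\end{lemma}

\begin{proof}
\step{Step 1: The pins control all solvable cells.}
Fix a $q$-pin. Call a cell \emph{pinned} if the open edges of $E(\sC)$ are exactly those of this pin, and \emph{empty} if there are none. Let $\ba^0$ be obtained by emptying every pinned cell. Given $\ba^0$, its empty cells are pinned independently with some probability $\pi>0$.

Let $\mathcal K$ be the kernel of $\Delta_{\ba^0}$ on functions $\Z^d\to\F_q$, and define $\psi_z(h)=h(s_z)-h(t_z)$ on $\mathcal K$. Call an empty cell $z$ of $\ba^0$ \emph{solvable} if $\Delta_{\ba^0}g=\delta_{s_z}-\delta_{t_z}$ for some $g:\Z^d\to\F_q$. We claim that, almost surely,
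\begin{equation}\label{e.span}
\psi_z\in\operatorname{span}\{\psi_y:\ y\ne z\text{ pinned}\}\quad\text{for every solvable }z.
\end{equation}

Let $Q$ be a cube of $n$ cells and let $z$ be a solvable cell of $Q$. If $h\in\mathcal K$ vanishes at both ends of every edge leaving $Q$, then $h\mathbf 1_Q\in\mathcal K$, and
\[
\psi_z(h)=\sum h\mathbf 1_Q\,\Delta_{\ba^0}g=\sum g\,\Delta_{\ba^0}(h\mathbf 1_Q)=0.
\]
So the functionals of the solvable cells of $Q$ span a space of dimension $O(n^{1-1/d})$.

Call $z$ \emph{free} if $\psi_z$ is outside the span of the functionals of the other pinned solvable cells of $Q$. The functionals of the free pinned cells are linearly independent. Given $\ba^0$, whether $z$ is free is independent of whether $z$ is pinned. Hence the expected number of free solvable cells is $O(n^{1-1/d}/\pi)=o(n)$. Stationarity gives \eqref{e.span}.

\step{Step 2: Two active values.}
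Suppose that $\Gamma_k$ and $\Gamma_l$, with $k\ne l$, would both be active in the cell $z$. Let $\ba$ be the configuration in which $z$ is empty. A $\Z_q$-valued harmonic function sends through $\Gamma_k$ a current equal to $\xi_k$ times its voltage. Modulo $q$, it has neither current nor voltage at the pins. After reducing and normalizing, we obtain for $i\in\{k,l\}$ a function $h_i$ with
\[
\Delta_{\ba^0}h_i=\xi_i(\delta_{s_z}-\delta_{t_z}),\qquad h_i(s_z)-h_i(t_z)=1,\qquad h_i(s_y)=h_i(t_y)\ \text{ for pinned }y.
\]
Thus $z$ is solvable. But $h=\xi_lh_k-\xi_kh_l$ lies in $\mathcal K$, is annihilated by every pinned $\psi_y$, and has $\psi_z(h)=\xi_l-\xi_k\ne0$. So \eqref{e.span} fails. Since $z$ is empty with positive probability, independently of the outside configuration, these outside configurations form a null set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.primes}]
Take $L=\lfloor(\log M)^{1/(d-1/2)}\rfloor$ and $W=3L$, and let $\mathcal P$ be the set of primes in $(M,2M]$. Each $q\in\mathcal P$ is in the range of Lemma \ref{l.pin}. Since $q\ge\exp(L^{3/2})$, the $\xi_k$ are distinct units modulo $q$.

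Let $\cL_{s,t}$ be the event that $s$ and $t$ are connected in the cell without using $E(\sC)$. By (P2), a cell is regular with probability at least $1-\exp(-L^c)$. By Lemma \ref{l.one}, Proposition \ref{p.comp} applies to $\cH_q$ with $\alpha=1/K$. Finally $|\mathcal P|\ge M^{1/2}$, so $\tau/\rho\le CL^d\exp(CL^{d-1}-\frac12L^{d-1/2})$. The average of $\theta_q$ is therefore at most $\exp(-L^c)$.
\end{proof}

\section{Unique continuation}\label{s.uc}
In this section $d\ge3$. Write $\varrho_R(h)$ for $R^{-d}$ times the number of edges of $S(h)$ in $B_R$. We prove that sparseness improves as the scale decreases.

\begin{prop}\label{p.decay}
There is $\varepsilon_0>0$ such that for each $\theta\in(0,\varepsilon_0]$, almost surely, for all large $R$ and all harmonic $h:\Cl\to\R$,
\[
\varrho_{10dR}(h)\le\theta\quad\Longrightarrow\quad\varrho_R(h)\le\theta/2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.uc} assuming Proposition \ref{p.decay}]
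Let $R$ run through the powers of $10d$, and put $\varepsilon=(10d)^{-d}\varepsilon_0$. If $h$ violates the bound in the theorem, then $\varrho_R(h)\le\varepsilon_0$ for infinitely many such $R$. Descend through the scales, using $\theta=\varepsilon_0,\varepsilon_0/2,\dots$ in turn. This gives radii $R_j$, independent of $h$, with $\varrho_R(h)\le2^{-j}\varepsilon_0$ for $R\ge R_j$.

In particular, these $h$ are exactly the harmonic functions for which $S(h)$ has density zero. They form a vector space. In a given ball, a generic element of this space has the union of all the supports as its support. That union therefore has density zero. It is also a stationary random set, so it is almost surely empty.
\end{proof}

To prove the proposition, we show that many active sockets, each with a nearby zero, are exponentially unlikely. This first gives a zero-one law: locally, $S(h)$ is either empty or full. It then gives a Peierls bound on the interface between these two phases.

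\subsection{Visibility}
Let $B$ be a cube and let $e=(s,t)$ be a dipole in $B^\circ=B\setminus\partial B$. Put
\[
N_B(e)=\sup\{|\nabla u(e)|:\ u\text{ harmonic on }B^\circ,\ \cE_B(u)\le1\}.
\]
Suppose that $e$ and a second dipole $e'$ lie in $B^\circ$, in one open component of $B$ which meets $\partial B$. Let $g_{B,e}$ be supported on the part of this component in $B^\circ$ and solve $-\Delta_\ba g_{B,e}=\delta_s-\delta_t$ on $B^\circ$. We say that $e$ is \emph{visible from $e'$ in $B$} if, in addition,
\[
|\nabla g_{B,e}(e')|>2N_B(e)N_B(e').
\]
This depends only on the edges of $B$.

For $y\ne0$ put $M_y=d\,yy^T/|y|^2-I$. By compactness, there is $c_0(d)\in(0,\frac12)$ such that, for all unit vectors $w,w'$, we have $|w\cdot M_yw'|>2c_0$ for at least half of the directions $y$.

\begin{lemma}\label{l.vis}
There is $A(d,\mathfrak p)$ with the following property. Let $e,e'$ be dipoles and put $v=v(e)$ and $v'=v(e'+y)$. As $|y|\to\infty$, the probability that $|v\cdot M_yv'|>c_0|v||v'|$ while $e$ is not visible from $e'+y$ in $B=[-A|y|,A|y|]^d$ tends to zero.
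\end{lemma}

\begin{proof}
All terms $o(1)$ tend to zero in probability. Put $r=|y|$ and $R=Ar$. For large $A$, the connectivity requirement follows from (P3).

\step{Step 1: The norms.}
Let $u$ be as in the definition of $N_B(e)$. By (P3), we may assume that $\|u\|_{B_{cR}}\le CR^{1-d/2}$. Theorem \ref{t.AD} with $k=1$ gives $p\in\R^d$ with $|p|\le CR^{-d/2}$ and $\nabla u(e)=p\cdot v+o(R^{-d/2})$, uniformly in $u$. The same argument applies around $y$. Hence
\[
N_B(e)\le(C|v|+o(1))R^{-d/2},\qquad N_B(e'+y)\le(C|v'|+o(1))R^{-d/2}.
\]

\step{Step 2: The coupling.}
The gradient at $y$ of the main term of \eqref{e.dipole} is $p=-\bar cr^{-d}M_yv$. For small $\eta>0$ and a suitable constant $a$, it follows that
\[
\|g_e-p\cdot\ell-a\|_{B_{\eta r}(y)}\le(C|v|\eta^2+o(1))r^{1-d}.
\]
Apply Theorem \ref{t.AD}(ii), with $k=0$ and centered at $y$, to this harmonic function. Letting $r\to\infty$ and then $\eta\to0$ gives $r^d\nabla g_e(e'+y)=-\bar c\,v\cdot M_yv'+o(1)$.

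Next, $w=g_e-g_{B,e}$ is harmonic on $B^\circ$, so it is orthogonal to $g_{B,e}$ in energy. Thus $\cE_{\Z^d}(w)=\nabla w(e)\le N_B(e)\cE_{\Z^d}(w)^{1/2}$, and so $|\nabla w(e'+y)|\le N_B(e)N_B(e'+y)$. The polarizations are bounded below in probability on the event that they are nonzero. The lemma follows once $\bar cc_0>4C^2A^{-d}$.
\end{proof}

The lemma remains true after conditioning on an event of positive probability, and so it applies with a given core sealed. By the polarization of a socket we mean that of $(s,t)$ with its core sealed. Putting a gadget back multiplies this vector by a positive scalar, since it changes $\ell$ by a multiple of $g_e$. We also note that
\begin{equation}\label{e.nondeg}
\P[v(s,t)=0\text{ for all terminals }s,t\mid\text{the core is sealed}]\longrightarrow0\quad\text{as }L\to\infty .
\end{equation}
Indeed, on this event $\ell$ is constant on the terminals in $\Cl$. Extended by that constant, it stays harmonic however $E(\sC)$ is resampled. So $v$ vanishes on all open edges of $E(\sC)$ in an unconditioned configuration, and this has vanishing probability by ergodicity.

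\subsection{The cost of a nearby zero}
\begin{lemma}\label{l.res}
Let $F\subset Q\subset\Z^d$ be finite, and let $B_1,\dots,B_n$ be disjoint cubes in $Q\setminus F$. Condition on each $B_i$ containing a given socket $e_i$, with its core, and on everything outside these $n$ cores. Suppose that, with its core sealed, $e_i$ is visible in $B_i$ from a given dipole $e_i'$ outside that core. Then with conditional probability at least $1-2^nK^{|F|-n}$, no function $u$ which is harmonic on $Q\setminus F$ for the graph induced on $Q$ has
\[
\nabla u(e_i)\ne0\quad\text{and}\quad\nabla u(e_i')=0\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Remove the $n$ cores from the graph induced on $Q$. Consider the functions $u$ such that
\[
-\Delta u=\sum_i\sigma_i(\delta_{s_i}-\delta_{t_i})\ \text{ on }Q\setminus F\ \text{ for some }\sigma\in\R^n,\qquad\nabla u(e_i')=0\ \text{ for all }i.
\]
Let $V$ be the space of their currents. It does not depend on the labels of the $e_i$. We claim that $\dim V\le|F|$.

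It suffices to show that the current vanishes if $\Delta u=0$ on $F$. Write $g_i=g_{B_i,e_i}$ and $w=u-\sum_i\sigma_ig_i$. Then $w$ is harmonic on each $B_i^\circ$, and $\sigma_i\nabla g_i(e_i')=-\nabla w(e_i')$. Visibility gives $|\sigma_i|N_{B_i}(e_i)\le\frac12\cE_{B_i}(w)^{1/2}$. As $w$ is orthogonal to every $g_i$ in energy,
\[
\cE_Q(w)=\sum_i\sigma_i\nabla w(e_i)\le\sum_i|\sigma_i|N_{B_i}(e_i)\cE_{B_i}(w)^{1/2}\le\tfrac12\cE_Q(w).
\]
So $w$ has no current. Then $\sigma_i\nabla g_i(e_i')=0$, whence $\sigma=0$. This proves the claim.

Putting back gadgets with labels $k_i$ imposes on $V$ the $n$ linear equations $\sigma_i=-\xi_{k_i}\nabla u(e_i)$. Their solution space is cut out by a set $I$ of at most $|F|$ of them. If no $\nabla u(e_i)$ vanishes identically on this space, then $I$ and $(k_i)_{i\in I}$ determine all the other labels. So there are at most $2^nK^{|F|}$ such label vectors. The labels are independent and uniform on $\{1,\dots,K\}$, and the lemma follows.
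\end{proof}

\subsection{A zero-one law}
\begin{prop}\label{p.01}
Let $S$ be a random set of open edges such that $(\ba,S)$ is stationary. Suppose that for every cube $Q$ there is a function, harmonic on $Q$, whose current on the edges meeting $Q$ has support exactly $S$. Then almost surely $S$ is empty or contains every open edge with $v\ne0$.
\end{prop}

\begin{proof}
Since $\ba$ is ergodic, we may pass to an ergodic component without changing its law. Suppose that the second alternative fails. Then there are an edge $e'$ and an arbitrarily small neighborhood $\mathcal O$ of a nonzero vector such that
\[
\delta=\P[e'\text{ is open},\ e'\notin S,\ v(e')\in\mathcal O]>0.
\]
Call a gadget active if its terminal edges lie in $S$. Fix $L$ and $(s,t)$, and write $e=(s,t)$.

\step{Step 1: One displacement.}
For large $y$, let $\mathcal B_y$ be the following event: the cell at the origin is an active socket; $e'+y$ is open and not in $S$; and, with the core sealed, $e$ is visible from $e'+y$ in the cube of Lemma \ref{l.vis}.

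Choose a sublattice of cells along which the translates of this cube are disjoint. Let $N$ be the number of its sockets well inside a large cube $Q$, and put $n=\lceil12N/K\rceil$. By Lemma \ref{l.res} with $F=\partial Q$, the conditional probability that the translate of $\mathcal B_y$ occurs at $n$ of them is at most
\[
\binom Nn2^nK^{|\partial Q|-n}\le2^{-n}K^{|\partial Q|}.
\]
This tends to zero, since $N$ grows like $|Q|$. By stationarity, $\P[\mathcal B_y\mid\text{socket}]\le12/K$.

\step{Step 2: Averaging over displacements.}
If $\mathcal O$ is small, then for each $v\ne0$ at least half of the directions $y$ satisfy $|v\cdot M_yv'|>\frac32c_0|v||v'|$ for all $v'\in\mathcal O$. By the ergodic theorem, the event defining $\delta$ has density $\delta$ in every cone. Sealing one core changes $v(e'+y)$ by $o(1)$ in probability, because $v(e')$ can be approximated by local functions. Averaging over $y\in B_r$ and letting $r\to\infty$, Lemma \ref{l.vis} therefore gives
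\[
\tfrac\delta2\,\P[\text{active and }v(e)\ne0\mid\text{socket}]\le12/K .
\]

\step{Step 3: Conclusion.}
As $W\to\infty$, choose events $\cL_{s,t}$ which approximate the event that $v(s,t)\ne0$ with the core sealed. By uniqueness of the infinite cluster, with probability tending to one there is at most one component joining the terminals to the boundary of the cell, and its terminals are those in the infinite cluster. If $\ell$ is not constant on them, the pairs with $v(s,t)\ne0$ form a connected graph. So the limiting probability of not being regular is at most the probability in \eqref{e.nondeg}.

Apply Proposition \ref{p.comp} to the space of real functions, harmonic on $Q$, whose current is supported in $S$. By Step 2 we may take $\alpha=24/(\delta K)+o(1)$ as $W\to\infty$. Letting $W\to\infty$ and then $L\to\infty$ shows that each edge lies in $S$ with probability zero.
\end{proof}

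We use the following consequence. Almost surely, for each $M$, and uniformly over harmonic $h:\Cl\to\R$,
\begin{equation}\label{e.01}
\bigl|\{x\in B_R:\ B_M(x)\text{ meets $S(h)$ and contains an open edge }e\notin S(h)\text{ with }v(e)\ne0\}\bigr|=o(R^d).
\end{equation}
Otherwise, take a sequence of counterexamples. Pass to a subsequential limit of the triple $(\ba,\mathbf 1_{\{v\ne0\}},S(h))$ seen from a uniform point of $B_R$. The limit is stationary, and by the ergodic theorem its first two coordinates have their original joint law. The hypothesis on $S$ in Proposition \ref{p.01} is local, so it passes to the limit. This contradicts the proposition.

\subsection{Contours}
Fix a small $\delta>0$ and a large $L$; both are chosen in Lemma \ref{l.cont}, depending only on $d$ and $A$. By \eqref{e.nondeg}, there is a pair $(s,t)$ whose polarization, with the core sealed, has a vector $v_0\ne0$ in its support. Take an orthonormal basis $y_1=v_0/|v_0|,y_2,\dots,y_d$. Then $|v_0\cdot M_{y_i}v_0|\ge|v_0|^2$ for each $i$. So $|v\cdot M_yv'|>c_0|v||v'|$ whenever $v,v'$ lie in a small neighborhood $\mathcal O$ of $v_0$ and the direction of $y$ is close to some $\pm y_i$.

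By martingale convergence, for any $\delta'>0$ there is a cylinder event $\cL$ outside $E(\sC)$ given which the polarization lies in $\mathcal O$ with probability at least $1-\delta'$. Take $W$ so large that $\cL$ depends only on the cell, and erase the labels of cells in which $\cL$ fails. Cells are now sockets independently, with some probability $\pi>0$. Consider the socket nearest to a given point. Looking at the $\lceil j/\pi\rceil$ nearest cells shows that its polarization is outside $\mathcal O$ with probability at most $(j+1)\delta'+e^{-j}$. We make this much smaller than $\delta$.

For a large $r$, associate to each \emph{site} $a\in\Z^d$ the point $r\sum_ia_iy_i$. Let $e_a$ be the socket nearest to this point, if there is one within distance $\sqrt r$. Call $a$ \emph{good} if $e_a$ and $e_b$ exist for all neighbors $b$ of $a$, and $e_a$, with its core sealed, is visible from each $e_b$ in the cube given by Lemma \ref{l.vis}. This depends only on the cells within distance $2dAr$ of the point, which we call the \emph{neighborhood} of $a$. The distance to the nearest socket is tight. By Lemma \ref{l.vis} we may therefore fix $r$ so that each site is good with probability at least $1-\delta$.

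For a cube $\Lambda$ of sites, let $Q(\Lambda)$ be the set of vertices in the cube with axes $y_i$ obtained by enlarging the corresponding set of points by $3dAr$. For $h$ harmonic on $Q(\Lambda)$, put
\[
\Sigma=\{a\in\Lambda:\ e_a\text{ exists and }\nabla h(e_a)\ne0\}.
\]
An \emph{interface edge} joins a site of $\Sigma$ to a neighboring site of $\Lambda\setminus\Sigma$. A \emph{contour} is a connected component of interface edges, where two edges are adjacent if they lie on a common unit square.

Each unit square contains an even number of edges of a contour $\gamma$. Hence $\gamma$ is the edge boundary in $\Lambda$ of a set $I_\gamma$ with $|I_\gamma|\le|\Lambda|/2$. By isoperimetry, $|I_\gamma|\le C|\gamma|^{d/(d-1)}$. Modulo $2$, the function $\mathbf 1_\Sigma-\sum_\gamma\mathbf 1_{I_\gamma}$ is constant, so
\begin{equation}\label{e.sea}
\mathbf 1_\Sigma\text{ is constant on }\Lambda\setminus\textstyle\bigcup_\gamma I_\gamma .
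\end{equation}

\begin{lemma}\label{l.cont}
For a suitable choice of $\delta$ and $L$, there are $C_1<\infty$ and a sequence $\eta_k\to0$ with the following property. Let $\Lambda$ have side $m$, let $\theta\in(0,1]$, and put $Q=Q(\Lambda)$ and $D=C_1\theta\log(e/\theta)m^{d-1}$. With probability at least $1-Ce^{-D/2}$, the following holds for every $h$ harmonic on $Q$ such that at most $\theta|\partial Q|$ vertices of $\partial Q$ touch $S(h)$. For all $k$,
\begin{equation}\label{e.cont}
\sum_{|\gamma|\ge2^k}|I_\gamma|\le\eta_k|\Lambda|+CD^{d/(d-1)},\qquad\sum_{|\gamma|<2^k}|I_\gamma|\le\tfrac14|\Lambda|+C2^kD .
\end{equation}
\end{lemma}

\begin{proof}
Fix the set $F\subset\partial Q$ of vertices touching $S(h)$, and fix a set of $n$ edges of $\Lambda$. At least $c_1n$ of these edges have mutually disjoint neighborhoods, where $c_1$ depends only on $d$ and $A$.

If all of them are interface edges, then either half of them have a bad endpoint in $\Sigma$, or half of them have a good endpoint in $\Sigma$. We use independence in the first case and Lemma \ref{l.res} in the second. Summing over the subsets and endpoints, the probability that some $h$ realizes this is at most
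\[
4^n\bigl(\delta^{c_1n/2}+2^nK^{|F|-c_1n/2}\bigr)\le\kappa^{2n}K^{|F|}.
\]
Here $\kappa>0$ can be made as small as we like by choosing $\delta$ small and $L$ large.

At most $C^n\binom{d|\Lambda|}{j}$ sets of $n$ edges consist of $j$ contours. If these contours have sizes in $[2^i,2^{i+1})$ and $j>\kappa^{2^i}|\Lambda|$, this number is at most $(C/\kappa)^n$. For large $C_1$, the sum of $K^{|F|}$ over the allowed sets $F$ is at most $e^{D/2}$. Take $\kappa$ small and sum over $i$, $j$ and $n\ge D$. Outside an event of probability $Ce^{-D/2}$, for every $i$, the number $j_i$ of contours with size in $[2^i,2^{i+1})$ satisfies
\[
j_i\le\kappa^{2^i}|\Lambda|\qquad\text{or}\qquad2^ij_i\le D.
\]
The first alternative contributes at most $C4^i\kappa^{2^i}|\Lambda|$ to $\sum|I_\gamma|$, and these terms add up to at most $|\Lambda|/4$ for small $\kappa$. The second contributes at most $CD2^{i/(d-1)}$, and it contributes nothing unless $2^i\le D$. Summing over $i$ gives \eqref{e.cont}.
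\end{proof}

\begin{proof}[Proof of Proposition \ref{p.decay}]
Constants may now depend on the fixed choices above, but not on $\theta$ or on the parameters $\eta,k,M$ below. Suppose that $\varrho_{10dR}(h)\le\theta$. By the pigeonhole principle, there is a centered cube $\Lambda$ of sites, with side comparable to $R$, such that $B_{2R}\subset Q(\Lambda)$ and at most $C\theta|\partial Q(\Lambda)|$ boundary vertices touch $S(h)$.

Fix $\eta>0$ and choose $k$ with $\eta_k\le\eta$. By Lemma \ref{l.cont} and the Borel--Cantelli lemma, for large $R$,
\begin{equation}\label{e.big}
|\Lambda|^{-1}\sum_{|\gamma|\ge2^k}|I_\gamma|\le\eta+C\bigl(\theta\log(e/\theta)\bigr)^{d/(d-1)}=:\zeta .
\end{equation}
Let $U$ be the union of the sets $I_\gamma$ with $|\gamma|<2^k$.

\step{Step 1: Typical tiles.}
Tile the lattice of sites by cubes $\Lambda'$ of side $M$. Call a tile \emph{occupied} if $Q(\Lambda')$ contains an edge of $S(h)$, and \emph{vacant} otherwise. If $M$ is large, then for large $R$ all but a fraction $\eta$ of the tiles in $\Lambda$ are \emph{typical}, meaning that they satisfy the following.
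\begin{itemize}
\item[(a)] The conclusion of Lemma \ref{l.cont} holds in $\Lambda'$ with $\theta=1$.
\item[(b)] At least $7/8$ of the sites $a\in\Lambda'$ have a socket $e_a$ with nonzero polarization.
\item[(c)] If $\Lambda'$ is occupied, then every open edge of $Q(\Lambda')$ with $v\ne0$ lies in $S(h)$.
\end{itemize}
Property (a) is local and has probability tending to one with $M$, so the law of large numbers applies. For (b), each site qualifies with probability at least $1-\delta$. We replace the event $\{v\ne0\}$ by a local event, which by the ergodic theorem changes an arbitrarily small density of cells, and use the law of large numbers again. Property (c) follows from \eqref{e.01}.

\step{Step 2: Conclusion.}
Away from a boundary layer whose width depends only on $k$, the set $U\cap\Lambda'$ comes from contours of $\Lambda'$ itself. For large $M$, (a) and the second bound in \eqref{e.cont} give $|U\cap\Lambda'|\le\frac13|\Lambda'|$ in a typical tile. By (b) and (c), at least half of each typical occupied tile lies in $\Sigma\setminus U$. At least half of each vacant tile lies outside $\Sigma\cup U$.

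By \eqref{e.sea} and \eqref{e.big}, either the typical occupied tiles or the vacant tiles make up a fraction at most $3\zeta$ of all tiles. The former make up a fraction at most $C\theta$, since each site of $\Sigma$ accounts for an edge of $S(h)$. So for small $\theta$ and $\eta$ most tiles are vacant, and it is the first alternative that holds.

Every edge of $S(h)$ in $B_R$ lies in $Q(\Lambda')$ for some occupied tile. Hence $\varrho_R(h)\le C(\zeta+\eta)$. This is at most $\theta/2$ if $\varepsilon_0$ is small and $\eta$ is a small multiple of $\theta$.
\end{proof}

\section{Functions bounded on a set of positive density}\label{s.ex}
By duality, Theorem \ref{t.ex} amounts to showing that sources placed on the sets $\Lambda^kX$ cannot screen a fixed dipole. We prove this by propagating smallness inwards from infinity. Throughout, sets are intersected with $\Cl$, and $d\ge2$.

\begin{lemma}\label{l.three}
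There is $\beta\in(0,1)$ such that for each $A>1$, almost surely, the following holds for all large $R$. Let $|z|\le AR$ and $R/A\le r_1\le r_2/2\le AR$. Let $u$ be harmonic, with $|u|\le1$, on the annulus $\{r_1<|x-z|<r_2\}$. Suppose that $|u|\le e^{-s}$, where $0\le s\le R^{\beta/2}$, on the part of the annulus within $10R^{1-\beta}$ of one of its boundary spheres. Then $|u(x)|\le R^Ce^{-\vartheta(x)s}$ on the annulus. Here $\vartheta$ is the affine function of $\log|x-z|$ which equals $1$ on that sphere and $0$ on the other.
\end{lemma}

\begin{proof}
We write $z=0$ and allow constants to depend on $A$. For $\mu\in\Z+\frac12$ and $w\in C_c^\infty(\R^d\setminus\{0\})$, we have the classical Carleman estimate
\begin{equation}\label{e.carl}
\int|x|^{2\mu-d}w^2\le16\int|x|^{2\mu+4-d}|\Delta w|^2 .
\end{equation}
Indeed, on spherical harmonics of degree $k$ and with $t=\log|x|$, we have $|x|^2\Delta=(\partial_t-k)(\partial_t+k+d-2)$. After conjugation by $e^{\mu t}$, the symbol of each factor has modulus at least $1/2$.

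Let $r=R^{1-4\beta}$, $\lambda=R^{1-\beta}$ and $\kappa=(r/\lambda)^3+r^{-\delta_0}(\lambda/r)^{d/2}$. Fix $\beta$ so small that $(R/r)^2\kappa\to0$. By the Borel--Cantelli lemma, for large $R$, Theorem \ref{t.AD} and (P1) apply at scales above $r/10$ around every point of $B_{R^2}$.

Take a smooth partition of unity $(\chi_j)$ at scale $r$, with $\chi_j$ supported in $B_r(x_j)$. Keep the indices for which $B_{2\lambda}(x_j)$ lies in the annulus, and put $N_j=\|u\|_{B_{2\lambda}(x_j)}$. Theorem \ref{t.AD} with $k=2$, applied in $B_\lambda(x_j)$, gives harmonic quadratic polynomials $P_j$ with
\[
\|u-P_j\|_{B_{4r}(x_j)}\le C\kappa\|u\|_{B_\lambda(x_j)}.
\]
By equivalence of norms, $|P_i-P_j|+r|\nabla(P_i-P_j)|\le C\kappa N_j$ on $B_r(x_j)$ whenever $i$ and $j$ are neighbors.

Put $w=\sum_j\chi_jP_j$. If all neighbors of $j$ were kept, then on $B_r(x_j)$,
\[
|w-P_j|+r^2|\Delta w|\le C\kappa N_j .
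\]
For the other indices, $|\Delta w|\le R^CN_j$ on $B_r(x_j)$, and $B_{2\lambda}(x_j)$ lies within $10\lambda$ of a boundary sphere.

For $|\mu|\le R^\beta$, the weight $|x|^\mu$ varies by a bounded factor on each ball $B_{2\lambda}(x_j)$. Let $I$ be the $\ell^2$ norm of $|x|^\mu u$ on the annulus, and let $I_\partial$ be its norm on the two boundary layers. Summing the local bounds and applying \eqref{e.carl} gives
\[
I\le C(R/r)^2\kappa\,I+R^CI_\partial .
\]
The first term can be absorbed. Now take $\mu$ within $1/2$ of $s/\log(r_2/r_1)$ if $u$ is small near the outer sphere, and within $1/2$ of $-s/\log(r_2/r_1)$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ex}]
Choose $a\ge2$ with $X\subset\{1/a<|x|<a\}$. Put $R_k=\Lambda^k$ and $\alpha=\min(\gamma,\beta)/4$. Fix a coordinate $\ell_i$ of $\ell$ and an edge $yy'$ of $\Cl$ with $\ell_i(y)\ne\ell_i(y')$. For large $k_0$ and $A_0$, define a weight $\omega$ equal to $1$ on $\bigcup_{k\ge k_0}R_kX$ and to $A_0\exp(|x|^\gamma)$ elsewhere.

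We show that there are no finitely supported $u$ and $g$ on $\Cl$ with
\begin{equation}\label{e.dual}
\delta_y-\delta_{y'}=\Delta_\ba u+g,\qquad\sum\omega|g|\le1 .
\end{equation}
The Hahn--Banach theorem then gives a function $h$ with $|h|\le\omega$ and $h(y)-h(y')\ge1$ which annihilates every $\Delta_\ba u$. This $h$ is harmonic, and it proves the theorem.

Suppose that \eqref{e.dual} holds. Summing $\Delta_\ba u$ over finite superlevel and sublevel sets shows that $|\nabla u|\le\sum|\Delta_\ba u|\le3$ on every open edge.

\step{Step 1: Smallness passes each obstacle.}
We claim that $|u|\le\exp(-R_k^\alpha)$ on the shell $T_k=\{R_k/3a\le|x|\le R_k/2a\}$ for every $k\ge k_0$. This is trivial for large $k$. Assume it for $k+1$, and put $R=R_k$ and
\[
\Omega=\{R/4a<|x|\le R_{k+1}/2a\}\setminus RX .
\]
The gradient bound gives $|u|\le R^C$ on $\Omega$. If $\Lambda\ge8a^2$, then $\sum_\Omega|g|\le\exp(-(R/4a)^\gamma)$. The Dirichlet Green's function of $\Omega$ is at most $|\Omega|$. So $u$ differs on $\Omega$ from a harmonic function $\tilde u$ by at most $R^C\exp(-(R/4a)^\gamma)$, which is negligible below.

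Apply Lemma \ref{l.three} to $R^{-C}\tilde u$ on $\{aR<|x|<R_{k+1}/2a\}$. This gives
\[
|\tilde u|\le R^C\exp\Bigl(-\frac{\log2}{\log\Lambda}\,\Lambda^\alpha R^\alpha\Bigr)\qquad\text{on }\{2aR\le|x|\le3aR\}.
\]
The open set $\{1/4a<|x|<4a\}\setminus X$ is connected. So a finite chain of balls, independent of $\Lambda$, leads inside it from $\{2a<|x|<3a\}$ to every point of $R^{-1}T_k$. Applying Lemma \ref{l.three} along the chain gives $c_X>0$, independent of $\Lambda$, such that
\[
|\tilde u|\le R^{C_X}\exp(-c_X\Lambda^\alpha R^\alpha/\log\Lambda)\quad\text{on }T_k .
\]
If $c_X\Lambda^\alpha\ge2\log\Lambda$ and $k_0$ is large, the claim follows. The required size of $k_0$ does not depend on $u$, $g$ or $A_0$.

\step{Step 2: Contradiction.}
Let $B$ be the ball whose boundary runs through the middle of $T_{k_0}$. By Green's identity, Step 1 and the polynomial growth of $\ell_i$, the sum $\sum_B\ell_i\Delta_\ba u$ tends to zero as $k_0\to\infty$. Also $|\sum_B\ell_ig|\le A_0^{-1}\max_B|\ell_i|$. By \eqref{e.dual}, these two sums add up to $\ell_i(y)-\ell_i(y')\ne0$. This is impossible once $k_0$, and then $A_0$, is large.
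\end{proof}

\end{document}
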